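\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\cO}{{\mathcal O}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\oK}{\overline{K}}
\newcommand{\oD}{\overline{D}}
\DeclareMathOperator{\KS}{KS}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title[Generic curves of given $p$-rank]{Newton polygons and $a$-numbers for\\ generic curves of given $p$-rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
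We prove that, in every characteristic $p>0$, the generic point of each component of the locus of smooth curves of genus $g$ and $p$-rank $f<g$ has $a$-number one and has the Newton polygon of the generic abelian variety of dimension $g$ and $p$-rank $f$. For odd $p$ the same holds for hyperelliptic curves. This answers questions of Pries and of Achter and Pries. We also show that, for $p>24g^2$, supersingular curves of genus $g$ have at most $g-1$ moduli, and the hyperelliptic ones have at most one.
\end{abstract}

\section*{Introduction}

The Frobenius acting on the cohomology of an abelian variety in characteristic $p$ gives rise to three basic invariants: the $p$-rank, the $a$-number and the Newton polygon. The stratifications which they define on the moduli space $\cA_g$ are well understood (\cite{OoEO,OoNP}). Much less is known about the values they take on Jacobians of smooth curves (see \cite{PrSurvey} for a survey).

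The $p$-rank is the exception. Faber and van der Geer (\cite{FG}) proved that the locus $\cM_g^f\subset\cM_g$ of curves of $p$-rank $f$ has pure codimension $g-f$. Glass and Pries (\cite{GP}) did the same, for odd $p$, for the locus $\cH_g^f$ in the moduli space $\cH_g$ of hyperelliptic curves. The proofs go by degeneration to singular curves, and they do not determine the other two invariants at the generic points of these loci.

More precisely, the generic principally polarized abelian variety of dimension $g$ and $p$-rank $f<g$ has $a$-number $1$. If $g-f\geq 2$, its Newton polygon $\nu_g^f$ has, apart from $0$ and $1$, only the slopes $1/(g-f)$ and $1-1/(g-f)$. Whether the generic curve of $p$-rank $f$ behaves in the same way is a question studied by Pries (\cite{Pr}) for the $a$-number and posed by Achter and Pries (\cite{APNewton}) for the Newton polygon. These papers give a positive answer for $g-f\leq 3$, and \cite{APNewton} finds the polygon $\nu_g^f$ on a component of $\cM_g^f$ for $g-f=4$. Other polygons have been obtained from cyclic covers under congruence conditions on $p$ (see, for example, \cite{LMPT}). To our knowledge, even the existence of one smooth curve with slopes $1/g$ and $1-1/g$ was open for general $g$ and $p$.
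\vspace{2mm}

We approach the problem through the infinitesimal variation of the Hodge filtration. In Section \ref{SEC:VAR} we set up this variation at the generic point of a subvariety of $\cM_g$. In Section \ref{SEC:FROB} we use the Frobenius to construct two regular differentials whose derivatives are strongly constrained. They are the input for Section \ref{SEC:MAIN}, where we answer the question in all cases:

\begin{theorem*}[Theorem \ref{THM:MAIN}]
Let $p$ be any prime, $g\geq 2$ and $0\leq f<g$. The generic point of every irreducible component of $\cM_g^f$ has $a$-number $1$ and Newton polygon $\nu_g^f$. If $p$ is odd, the same holds for $\cH_g^f$.
\end{theorem*}

The idea is easiest to describe for $f=0$. A family of curves of $p$-rank zero carries a regular differential $\alpha$ which is horizontal for the Gauss--Manin connection. The family thus behaves like a leaf of the isoperiodic foliation of complex geometry (see \cite{McM}), and its tangent vectors are supported on the zeros of $\alpha$. If the $a$-number or the polygon is not the expected one, there is a second differential $\beta$ such that all the tangent vectors annihilate $\beta^2$. A count of vanishing orders (Proposition \ref{PROP:COUNT}) then shows that the family is too small to be a component of the stratum.
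\vspace{2mm}

In Section \ref{SEC:SS} the same two differentials are applied to deeper strata. We show that, for $p>24g^2$, curves whose smallest slope is $\lambda>0$ have at most $g-3+\lfloor 1/\lambda\rfloor$ moduli, and at most $\lfloor 1/\lambda\rfloor-1$ if they are hyperelliptic (Theorem \ref{THM:SLOPE}). For supersingular curves the bounds are $g-1$ and $1$. The general bounds we are aware of are $2g-4$ and $g-2$ for $g\geq3$, which hold because generic curves of $p$-rank zero are not supersingular (\cite{OoHyp,APMon,APHyp}).

\section{Infinitesimal variations in characteristic $p$}
\label{SEC:VAR}

We fix an algebraically closed field $k$ of characteristic $p>0$ and an integer $g\geq2$. The invariants of a curve over an extension of $k$ are computed over an algebraic closure. A curve of genus $g$ has $2g$ slopes in $[0,1]$, counted with multiplicity. They are symmetric under $\lambda\mapsto1-\lambda$, the product of each slope with its multiplicity is an integer, and the $p$-rank $f$ is the multiplicity of $0$.

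\begin{definition}
Let $n=g-f\geq1$. The {\bf generic polygon} $\nu_g^f$ has the slopes $0$ and $1$ with multiplicity $f$. Its other slopes are $1/n$ and $1-1/n$, each with multiplicity $n$, if $n\geq3$, and they all equal $1/2$ if $n\leq2$. For a curve of $p$-rank $f<g$ we denote by $\lambda$ its smallest positive slope and we set $r=\lfloor1/\lambda\rfloor\geq2$.
\end{definition}

\begin{remark}
\label{REM:R}
If $\lambda<1/2$, its multiplicity lies between $1/\lambda$ and $n$. Hence $\nu_g^f$ is the only possible polygon when $n\leq2$. For $n\geq2$ we have $r\leq n$, with equality if and only if the polygon is $\nu_g^f$.
\end{remark}

Let $Z\subset\cM_g$ be an irreducible locally closed subvariety. We replace it by a reduced component of its preimage in a fine moduli scheme of curves with level structure prime to $p$. Let $K$ be a separable closure of $k(Z)$, let $\oK$ be an algebraic closure of $K$ and let $C/K$ be the corresponding curve. From now on $f,n,\lambda,r$ and the $a$-number $a$ are those of $C$, and we assume $f<g$.

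The $K$-vector space $\Theta=\Der_k(K)$ has dimension $\dim Z$, and the Kodaira--Spencer map
$$\KS:\Theta\to H^1(T_C)$$
is injective, because $Z$ is a subscheme of the moduli scheme. We speak of the {\bf hyperelliptic case} when $p$ is odd and $C$ is hyperelliptic. In this case the image of $\KS$ is fixed pointwise by the hyperelliptic involution $\iota$.
\vspace{2mm}

Set $D=H^1_{dR}(C/K)$ and $H=H^0(\omega_C)\subset D$. The cup product $\langle\ ,\ \rangle$ is a symplectic form on $D$ for which $H$ is isotropic. Each $\partial\in\Theta$ acts on $D$ by the Gauss--Manin connection $\nabla_\partial$ (\cite{KO}), and an element killed by all the $\nabla_\partial$ is called {\bf horizontal}.

We recall the description by cocycles. Choose an affine cover $\{C_i\}$ of $C$ and derivations $\partial_i$ of $\cO(C_i)$ extending $\partial$. Then $\KS(\partial)$ is the class of $(\partial_j-\partial_i)$. For $\eta\in H$, the class $\nabla_\partial\eta$ is represented by $\big(L_{\partial_i}\eta,\ \eta(\partial_j-\partial_i)\big)$, where $L_\delta(s\,dt)=\delta(s)\,dt+s\,d\delta(t)$ and $d$ is the differential over $K$. This has two consequences. First, up to a universal sign,
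\begin{equation}
\label{EQ:KS}
\langle\nabla_\partial\eta,\eta'\rangle=\KS(\partial)\cdot\eta\eta'\qquad\mbox{ for }\eta,\eta'\in H,
\end{equation}
where the dot is Serre duality between $H^1(T_C)$ and $H^0(\omega_C^{\otimes2})$. Second, if both $\eta$ and $\nabla_\partial\eta$ lie in $H$, there are $h_i\in\cO(C_i)$, unique up to a common constant, such that
\begin{equation}
\label{EQ:H}
L_{\partial_i}\eta=\nabla_\partial\eta+dh_i,\qquad \eta(\partial_j-\partial_i)=h_j-h_i.
\end{equation}

The absolute Frobenius gives a $p$-linear map $F:D\to D$, which sends a cocycle $(\eta_i,s_{ij})$ to $(0,s_{ij}^p)$. In particular $Fx$ is horizontal for every $x\in D$. For a subspace $A\subset D$ we write $F(A)$ for the $K$-span of the elements $Fx$ with $x\in A$. It is stable under $\nabla$.

By \cite{Oda}, $D\otimes\oK$ is the Dieudonn\'e module of the $p$-torsion of the Jacobian. It carries an operator $V$ with
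\begin{equation}
\label{EQ:FV}
VF=0,\qquad \ker F=\operatorname{Im}V=H\otimes\oK,\qquad \langle Fx,y\rangle=\langle x,Vy\rangle^p.
\end{equation}
We will use the following standard facts.
\begin{itemize}
\item We have $\dim F(A)=\dim A-\dim(A\cap H)$, and $F(D)$ is isotropic of dimension $g$.
\item $F(D)\cap H$ is the space of exact regular differentials, and its dimension is $a$.
\item The subspace $U=\bigcap_iF^i(D)$ has dimension $f$. It is stable under $\nabla$, and $U\cap H=0$.
\end{itemize}

The next lemma is a form of the principle that, where a symmetric map has constant rank, its first order variations annihilate the products of elements of its kernel. Compare \cite{Kob} for the Hasse--Witt matrix and \cite[Lemma 1.3]{FP} for complex curves.

\begin{lemma}
\label{LEM:EXACT}
For all $\eta,\eta'\in F(D)\cap H$ and all $\partial\in\Theta$ we have $\KS(\partial)\cdot\eta\eta'=0$.
\end{lemma}

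\begin{proof}
Both $\nabla_\partial\eta$ and $\eta'$ belong to the isotropic space $F(D)$, so the claim follows from \eqref{EQ:KS}.
\end{proof}

\section{Frobenius and horizontal differentials}
\label{SEC:FROB}

Here we recall what we need about Dieudonn\'e crystals and construct the differentials $\alpha$ and $\beta$. We refer to \cite{BBM} and \cite{Katz} for the general theory.
\vspace{2mm}

Set $\oD=D/U$. It inherits $\nabla$ and $F$, and $V$ acts on $\oD\otimes\oK$. We identify $H$ with its image in $\oD$. The map $F$ is nilpotent on $\oD$ and the formula $\dim F(A)=\dim A-\dim(A\cap H)$ still holds there. Moreover $\dim F(\oD)=n$ and $\dim(F(\oD)\cap H)=a$.

Let $\Lambda\supset W(k)$ be a Cohen ring of $K$, with a lift $\sigma$ of the Frobenius. Let $M$ be the value on $\Lambda$ of the contravariant Dieudonn\'e crystal of the identity component of the $p$-divisible group of the Jacobian of $C$. It is a free $\Lambda$-module with a connection $\nabla$ and an injective $\sigma$-linear map $F$, and it has the following properties.
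\begin{itemize}
\item[(a)] $M/pM=\oD$, compatibly with $\nabla$ and $F$.
\item[(b)] $\nabla\circ F=(F\otimes d\sigma)\circ\nabla$. Since $d\sigma$ is divisible by $p$, it follows that $\nabla(F^ix)$ is divisible by $p^i$ for all $x\in M$.
\item[(c)] After extending scalars along the $\sigma$-equivariant map $\Lambda\to W(\oK)$ we obtain a Dieudonn\'e module, with $VF=FV=p$, whose slopes are the positive slopes of $C$. In particular there is a constant $c$ such that $F^iM\subset p^{\lfloor\lambda i\rfloor-c}M$ for all $i$.
\end{itemize}

Let $e\geq1$ be the largest integer with $F^e(\oD)\neq0$, and fix $x\in\oD$ with $F^ex\neq0$. The elements $Fx,\dots,F^ex$ are horizontal and linearly independent. For $0\leq j\leq e$ we let $N_j$ be the span of the last $j$ of them. Then $N_j$ is stable under $\nabla$, and for $j\geq1$ we have
\begin{equation}
\label{EQ:N}
F(N_j)=N_{j-1}=\{y\in N_j\,|\,F^{j-1}y=0\}.
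\end{equation}
Since $F$ kills $F^ex$, this element is the image of a differential $\alpha\in H$, which we fix for the rest of the paper. The subspaces $F^i(D)$ used here belong to the canonical filtration of Ekedahl and Oort (\cite{OoEO}).

\begin{lemma}
\label{LEM:ALPHA}
The differential $\alpha$ is exact and $\nabla_\partial\alpha\in U$ for all $\partial\in\Theta$. Moreover $e=n$ if $a=1$.
\end{lemma}

\begin{proof}
The image of $\alpha$ in $\oD$ is horizontal and lies in $F(\oD)$. As $U\subset F(D)$, this gives the first two assertions. For $1\leq i\leq e$ the number $\dim F^i(\oD)-\dim F^{i+1}(\oD)=\dim(F^i(\oD)\cap H)$ lies between $1$ and $a$. These $e$ numbers add up to $n$, which gives the last assertion.
\end{proof}

The Newton polygon is not determined by $D$. It enters through the next lemma, where we divide the iterates of $F$ by powers of $p$.

\begin{lemma}
\label{LEM:BETA}
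Assume $n\geq2$. There is $\beta\in H$, not proportional to $\alpha$, such that:
\begin{itemize}
\item[(i)] all the classes $\nabla_\partial\beta$ lie in one subspace of $D$ which contains $\alpha$ and has dimension at most $f+r$;
\item[(ii)] if $a=1$ and $r<n$, then $\KS(\partial)\cdot\beta^2=0$ for all $\partial\in\Theta$.
\end{itemize}
\end{lemma}

\begin{proof}
Lift $x$ to $\tilde x\in M$ and write $F^i\tilde x=p^{v_i}\tilde y_i$ with $\tilde y_i\notin pM$. Let $y_i\neq0$ be the image of $\tilde y_i$ in $\oD$, and set $S=\{i\,|\,y_i\in H\}$.

If $i\notin S$, then $v_{i+1}=v_i$ and $y_{i+1}=Fy_i$. If $i\in S$, then $F\tilde y_i$ is divisible by $p$, but not by $p^2$ because $VF=p$. So in this case $v_{i+1}=v_i+1$ and $Vy_{i+1}=y_i$. As $v_1=0$, we have $v_i<i$ for all $i\geq1$. From (b) and from $V^i\tilde y_i=p^{i-v_i}\tilde x$ we deduce that
\begin{equation}
\label{EQ:Y}
y_i\mbox{ is horizontal and }V^iy_i=0\qquad\mbox{ for all }i\geq1.
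\end{equation}

Suppose first that $y_i$ is not proportional to $\alpha$ for some $i\in S$. Note that $i\geq1$, and let $\beta\in H$ be the differential with image $y_i$. Then $\nabla_\partial\beta\in U$, so (i) holds with the subspace $U+K\alpha$. By \eqref{EQ:Y}, $V^i\beta$ lies in $(U\cap H)\otimes\oK=0$. Hence $\beta$ is orthogonal to $F^i(D)\supset U$ by \eqref{EQ:FV}, and (ii) follows from \eqref{EQ:KS}.
\vspace{2mm}

Suppose now that $y_i\in K\alpha$ for all $i\in S$. The integer $v_i$ counts the elements of $S$ smaller than $i$. By (c) and the inequality $\lambda>1/(r+1)$, there are two consecutive elements $s$ and $s+j$ of $S$ with $1\leq j\leq r$. The element $y=y_{s+1}$ is horizontal and satisfies $F^jy=0$. Moreover $Vy$ is a nonzero multiple of $\alpha$, so $y\notin F(\oD)$.

If $j>e$, then $e<r\leq n$ by Remark \ref{REM:R}, so $N_e\neq F(\oD)$. In this case we replace $j$ by $e$, and $y$ by an element $Fx'\notin N_e$ with $x'\in\oD$. In either case we have
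$$1\leq j\leq\min(e,r),\qquad y\mbox{ is horizontal},\qquad y\notin N_j,\qquad F^jy=0.$$

Let $y'$ be the last term of the sequence $y,Fy,F^2y,\dots$ which is not in $N_j$. It is horizontal. The element $Fy'\in N_j$ is killed by $F^{j-1}$, so it lies in $N_{j-1}$ by \eqref{EQ:N}. The space $A=N_j+Ky'$ thus has dimension $j+1$ and satisfies $F(A)=N_{j-1}$, whence $\dim(A\cap H)=2$. On the other hand $N_j\cap H=K\alpha$. So there is $\beta\in H$, not proportional to $\alpha$, with
$$\beta\in y'+N_j\quad\mbox{ in }\oD.$$
It follows that the image of $\nabla_\partial\beta$ in $\oD$ lies in $N_j$. The preimage of $N_j$ in $D$ has dimension $f+j$ and contains $\alpha$, which proves (i).

Under the hypotheses of (ii) we have $j\leq r<n=e$ by Lemma \ref{LEM:ALPHA}, and no replacement was made. Hence $N_j\subset F^2(\oD)$, so that $\nabla_\partial\beta\in F^2(D)$. Moreover $V\beta=Vy'$ is a multiple of $\alpha$ in $\oD\otimes\oK$, so $V^2\beta\in(U\cap H)\otimes\oK=0$. By \eqref{EQ:FV}, $\beta$ is orthogonal to $F^2(D)$, and (ii) follows from \eqref{EQ:KS}.
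\end{proof}

\section{Curves of given $p$-rank}
\label{SEC:MAIN}

This section is devoted to our main result.

\begin{theorem}
\label{THM:MAIN}
Let $p$ be any prime, $g\geq2$ and $0\leq f<g$. The generic point of every irreducible component of $\cM_g^f$ has $a$-number $1$ and Newton polygon $\nu_g^f$. If $p$ is odd, the same holds for $\cH_g^f$. In particular, there is a smooth curve of genus $g$ over $\overline{\mathbb F}_p$ with these invariants, and it can be taken hyperelliptic if $p$ is odd.
\end{theorem}

The restriction on $p$ for $\cH_g^f$ is necessary: in characteristic $2$, hyperelliptic curves of $2$-rank zero have $a$-number $\lfloor(g+1)/2\rfloor$ (\cite{EP}).
\vspace{2mm}

The proof rests on two propositions, which hold for any $Z$ as in Section \ref{SEC:VAR}. Set
$$\Theta_0=\{\partial\in\Theta\,|\,\nabla_\partial\alpha=0\}.$$
By Lemma \ref{LEM:ALPHA} this is the kernel of a $K$-linear map $\Theta\to U$, so
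\begin{equation}
\label{INEQ:THETA}
\dim Z\leq\dim\Theta_0+f.
\end{equation}
Let $\Delta$ be the divisor of $\alpha$. Contraction with $\alpha$ gives an exact sequence
$$0\to T_C\to\cO_C\to\cO_\Delta\to0,$$
whose coboundary embeds $H^0(\cO_\Delta)/K$ in $H^1(T_C)$. For $\partial\in\Theta_0$, the functions $h_i$ attached to $\alpha$ by \eqref{EQ:H} glue to a section of $\cO_\Delta$ with coboundary $\KS(\partial)$.

Let $T\subset H^0(\cO_\Delta)\otimes\oK$ be the span of the preimage of $\KS(\Theta_0)$. Then
\begin{equation}
\label{EQ:DIMT}
\dim T=\dim\Theta_0+1.
\end{equation}
The coboundary of $h$ pairs with a quadratic differential $Q$ to give $\pm\sum_P\Res_P(hQ/\alpha)$, where $P$ runs over the zeros of $\alpha$ in $C(\oK)$. If $\alpha$ vanishes to order $\mu$ at $P$, an element of $T$ whose component at $P$ is not zero has an order at $P$, which lies in $\{0,\dots,\mu-1\}$.

The first proposition expresses the fact that the zeros of $\alpha$ do not split at the generic point of $Z$. Some care is needed, since they may be inseparable over $K$.

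\begin{proposition}
\label{PROP:ORDERS}
Let $P\in C(\oK)$ be a zero of $\alpha$ of order $\mu$. Among the orders at $P$ of the elements of $T$, at most one is not divisible by $p$. If such an order occurs, then $p$ divides $\mu$ and $P$ is not $K$-rational.
\end{proposition}

\begin{proof}
Let $z$ be an \'etale coordinate, defined over $K$, at the closed point of $C$ below $P$. As $K$ is separably closed, the minimal polynomial of $z(P)$ has the form $z^q-t$, with $t\in K$ and $q$ a power of $p$. We have $q=1$ if $P$ is $K$-rational. The function $z^q-t$ is a uniformizer at the closed point, so $\alpha=(z^q-t)^m\alpha_0$, where $\alpha_0$ is a local generator of $\omega_C$ and $\mu=mq$.

Let $\partial\in\Theta_0$. Near $P$ we choose the extension $\partial_i$ with $\partial_i(z)=0$. Then \eqref{EQ:H} gives
$$dh_i=L_{\partial_i}\alpha\equiv-m\,\partial(t)\,(z^q-t)^{m-1}\alpha_0\pmod{(z^q-t)^m}.$$
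In the local parameter $w=z-z(P)$ we have $z^q-t=w^q$. By linearity, every element of $T$ has a representative $h$ at $P$ such that
$$dh\equiv c\,w^{\mu-q}\alpha_0\pmod{w^\mu}\qquad\mbox{ for some }c\in\oK.$$
If $h$ has order $j<\mu$ and $p\nmid j$, then $dh$ has order $j-1$. This forces $j=\mu-q+1$, and hence $q>1$.
\end{proof}

The second proposition turns quadratic differentials annihilated by the tangent vectors into a bound on the dimension.

\begin{proposition}
\label{PROP:COUNT}
Let $E\subset H$ be a subspace of dimension $m$ containing $\alpha$, such that $\KS(\partial)\cdot\eta\eta'=0$ for all $\partial\in\Theta_0$ and $\eta,\eta'\in E$. If $p=2$, assume also either that $E\subset F(D)$, or that $a=1$ and $m=2$. Then
$$\dim Z\leq2g-2+f-m.$$
In the hyperelliptic case we have $\dim Z\leq g+f-m$.
\end{proposition}

\begin{proof}
We extend scalars to $\oK$. The hypothesis says that
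\begin{equation}
\label{EQ:RES}
\sum_P\Res_P\frac{h\,\eta\eta'}{\alpha}=0\qquad\mbox{ for all }h\in T\mbox{ and }\eta,\eta'\in E.
\end{equation}
By \eqref{INEQ:THETA} and \eqref{EQ:DIMT}, the first bound will follow from
\begin{equation}
\label{INEQ:GOAL}
\dim T+(m-1)\leq2g-2.
\end{equation}

Let $P_1,\dots,P_s$ be the zeros of $\alpha$, with orders $\mu_1,\dots,\mu_s$. For each $l$ we define two subsets of $\{0,\dots,\mu_l-1\}$:
\begin{itemize}
\item $J_l$ is the set of orders at $P_l$ of those $h\in T$ whose components at $P_{l+1},\dots,P_s$ are zero;
\item $I_l$ is the set of orders smaller than $\mu_l$ at $P_l$ of those $\eta\in E$ for which $\eta/\alpha$ is regular at $P_1,\dots,P_{l-1}$.
\end{itemize}
Their cardinalities are the dimensions of the graded pieces of filtrations of $T$ and of $E/\langle\alpha\rangle$. Hence $\sum|J_l|=\dim T$ and $\sum|I_l|=m-1$. If $h,\eta,\eta'$ are as in these definitions, only $P_l$ contributes to \eqref{EQ:RES}, so $h\eta\eta'/\alpha$ cannot have a simple pole there. Dropping the index $l$, we get
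\begin{equation}
\label{EQ:NOSUM}
i+i'+j\neq\mu-1\qquad\mbox{ for all }i,i'\in I\mbox{ and }j\in J.
\end{equation}
To obtain \eqref{INEQ:GOAL} it suffices to show that $|I|+|J|\leq\mu$, and for this we may assume $J\neq\emptyset$.
\vspace{2mm}

Assume that $p$ is odd, and set $b=\mu-1-\min J$. By \eqref{EQ:NOSUM}, none of the sets $\{i,b-i\}$ with $0\leq i\leq b/2$ is contained in $I$. Hence
$$|I|\leq\mu-\lfloor b/2\rfloor-1.$$
On the other hand $J\subset[\mu-1-b,\mu-1]$, and we apply Proposition \ref{PROP:ORDERS}. If $J$ consists of multiples of $p$, then $|J|\leq\lfloor b/p\rfloor+1$. Otherwise $p$ divides $\mu$, the interval contains exactly $\lfloor(b+1)/p\rfloor$ multiples of $p$, and $|J|\leq\lfloor(b+1)/p\rfloor+1$. Since $\lfloor(b+1)/3\rfloor\leq\lfloor b/2\rfloor$ for all $b\geq0$, in both cases $|J|\leq\lfloor b/2\rfloor+1$, as needed.
\vspace{2mm}

Assume that $p=2$ and $E\subset F(D)$. Exact differentials have even order, so $\mu$ and the elements of $I$ are even. If the elements of $J$ are even too, both sets have at most $\mu/2$ elements. Otherwise $J$ contains exactly one odd number $j$, and $|J|\leq\mu/2+1$. By \eqref{EQ:NOSUM} the set of even numbers $\{0,\mu-1-j\}$ is not contained in $I$, so $|I|\leq\mu/2-1$.

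If $p=2$, $a=1$ and $m=2$, we prove \eqref{INEQ:GOAL} directly. Write $E=\langle\alpha,\varphi\alpha\rangle$ with $\varphi$ non-constant. The differential $(\varphi\alpha)^2/\alpha=\varphi^2\alpha$ is exact and not proportional to $\alpha$. As $a=1$, it has a pole. Hence \eqref{EQ:RES} is a nontrivial linear condition on $H^0(\cO_\Delta)$, and $\dim T\leq2g-3$.
\vspace{2mm}

It remains to treat the hyperelliptic case. The involution $\iota$ fixes $\KS(\Theta_0)$ and changes the sign of $\alpha$. So $T$ is the direct sum of the constants and of its anti-invariant part $T^-$, and $\dim T^-=\dim\Theta_0$. We repeat the construction with $T^-$ in place of $T$, letting $P_1,\dots,P_s$ represent the $\iota$-orbits of zeros of $\alpha$. Conjugate points give equal residues in \eqref{EQ:RES}, so \eqref{EQ:NOSUM} still holds. At a point which is not a Weierstrass point we get $|I|+|J|\leq\mu$ as before.

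At a Weierstrass point, $\mu$ and the elements of $I$ are even, while the elements of $J$ are odd. The point is $K$-rational, because the fixed scheme of $\iota$ is \'etale, so $J$ consists of multiples of $p$. If $J\neq\emptyset$, write $\mu-1-\min J=2b$. Then $|J|\leq\lfloor b/p\rfloor+1$, and \eqref{EQ:NOSUM} gives $|I|\leq\mu/2-\lfloor b/2\rfloor-1$. Thus $|I|+|J|\leq\mu/2$, and this is clear also if $J=\emptyset$. Summing over the orbits we find $\dim\Theta_0+(m-1)\leq g-1$, and \eqref{INEQ:THETA} gives the second bound.
\end{proof}

Taking $E=F(D)\cap H$, which is allowed by Lemmas \ref{LEM:EXACT} and \ref{LEM:ALPHA}, we obtain a bound for every value of the $a$-number.

\begin{corollary}
\label{COR:ANUMBER}
If the generic curve of an irreducible subvariety $Z\subset\cM_g$ has $p$-rank $f<g$ and $a$-number $a$, then $\dim Z\leq2g-2+f-a$. If $p$ is odd and $Z\subset\cH_g$, then $\dim Z\leq g+f-a$.
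\end{corollary}

The theorem now follows by comparing these bounds with the dimension of the strata.

\begin{proof}[Proof of Theorem \ref{THM:MAIN}]
The locus $\cM_g^f$ is non-empty of pure dimension $2g-3+f$ (\cite{FG}, see also \cite{APMon}). For odd $p$, the locus $\cH_g^f$ is non-empty of pure dimension $g-1+f$ (\cite{GP}, see also \cite{APHyp}). Let $Z$ be a component of one of them. Corollary \ref{COR:ANUMBER} gives $a\leq1$, and $a\geq1$ because $\alpha$ is exact.

Suppose that the Newton polygon of $C$ is not $\nu_g^f$. By Remark \ref{REM:R} we have $n\geq3$ and $r<n$. Let $\beta$ be given by Lemma \ref{LEM:BETA} and set $E=\langle\alpha,\beta\rangle$. For $\partial\in\Theta_0$, the class $\KS(\partial)$ annihilates $\alpha^2$ and $\alpha\beta$ by \eqref{EQ:KS}, and it annihilates $\beta^2$ by part (ii) of that lemma. Proposition \ref{PROP:COUNT} with $m=2$ yields $\dim Z\leq2g-4+f$, and $\dim Z\leq g-2+f$ in the hyperelliptic case. This is a contradiction.

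Both invariants take their generic values on a dense open subset of $Z$. Taking $k=\overline{\mathbb F}_p$ gives the last assertion.
\end{proof}

\section{Newton strata in large characteristic}
\label{SEC:SS}

Throughout this section we assume $p>24g^2$. For a subspace $E\subset H$ of dimension $2$ we set
$$\Theta_E=\{\partial\in\Theta\,|\,\nabla_\partial E\subset E\}.$$
We call $E$ {\bf primitive} if there is no separable morphism $\pi:C\to X$ of degree at least $2$, onto a smooth curve over $K$, with $E\subset\pi^*H^0(\omega_X)$.

The following lemma is modelled on the deformation theory of curves in a complex abelian surface. It uses the adjoint form of Collino and Pirola (\cite{CP}), and its hyperelliptic part is the analogue of Pirola's rigidity theorem (\cite{Pir}). The last step of the proof is a quantitative substitute for Seidenberg's theorem (\cite{Sei}) that, in characteristic zero, derivations extend to the normalization.

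\begin{lemma}
\label{LEM:ADJOINT}
If $E$ is primitive, then $\dim\Theta_E\leq g-2$. In the hyperelliptic case $\Theta_E=0$.
\end{lemma}

\begin{proof}
Let $\eta,\eta'$ be a basis of $E$. For $\partial\in\Theta_E$ let $h_i,h_i'$ be the functions attached to them by \eqref{EQ:H}. The forms $h_i\eta'-h_i'\eta$ agree on the overlaps. The resulting element of $H$ is independent of the choices modulo $E$, so we get a $K$-linear map
$$\rho:\Theta_E\to H/E.$$
In the hyperelliptic case we can take the cover and the $\partial_i$ invariant under $\iota$, and $h_i,h_i'$ anti-invariant. The glued form is then invariant, so it vanishes and $\rho=0$. It is therefore enough to prove that $\rho$ is injective.
\vspace{2mm}

Let $\rho(\partial)=0$. Adding constants to $h_i$ and $h_i'$, we may assume that $h_i/\eta=h_i'/\eta'$. Call this rational vector field $\theta_i$. By \eqref{EQ:H}, the derivation $\delta=\partial_i-\theta_i$ of $K(C)$ does not depend on $i$, and
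$$L_\delta\eta=\nabla_\partial\eta\in E,\qquad L_\delta\eta'=\nabla_\partial\eta'\in E.$$
If every $\theta_i$ is regular on $C_i$, then $\KS(\partial)=0$ and so $\partial=0$. Suppose instead that some $\theta_i$ has a pole at a closed point $P\in C_i$. Then $P$ is a zero of $\eta$. Its degree is a power of $p$ and is at most $2g-2$, so $P$ is $K$-rational.

Exchanging $\eta$ and $\eta'$ if necessary, we may assume that $\varphi=\eta'/\eta$ is regular at $P$. Its degree $d_1$ satisfies $2\leq d_1\leq2g-2<p$, so $d\varphi\neq0$. Let $\psi$ be one of the functions $(\eta/d\varphi)^{\pm1}$, chosen regular at $P$. Its degree $d_2$ is at most the number of zeros of $d\varphi$, so $d_2\leq2g-2+2d_1\leq6g-6$. We have
$$\delta(\varphi)=\frac{L_\delta\eta'}{\eta}-\varphi\,\frac{L_\delta\eta}{\eta}\in K[\varphi],\qquad
\pm\frac{\delta(\psi)}{\psi}=\frac{L_\delta\eta}{\eta}-\frac{d\,\delta(\varphi)}{d\varphi}\in K[\varphi].$$
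Hence the ring $R=K[\varphi,\psi]\subset\cO_{C,P}$ is stable under $\delta$.

We claim that $K(\varphi,\psi)=K(C)$. This subfield defines a finite morphism $C\to X$ of degree at most $d_1<p$, which is thus separable and tame, and $X$ is smooth since $C$ is. The forms $\eta$ and $\eta'$ descend to $X$, where they are regular by tameness. As $E$ is primitive, the degree is $1$.
\vspace{2mm}

Let $z$ be a uniformizer at $P$, and let $\partial'$ be the extension of $\partial$ with $\partial'(z)=0$. It does not decrease orders at $P$. We have $\delta=\partial'+\delta(z)\,d/dz$, where $\delta(z)$ has a pole. Setting $b=1-\ord_P\delta(z)\geq2$, we get
$$\ord_P\delta(u)=\ord_Pu-b\qquad\mbox{ whenever }p\nmid\ord_Pu.$$
If some $u\in R$ had order smaller than $p$ and not divisible by $b$, repeated application of $\delta$ would produce an element of $R$ of negative order. So every order smaller than $p$ of an element of $R$ is a multiple of $b$.

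By the claim, the monomials $\varphi^i\psi^j$ with $0\leq i\leq d_2$ and $0\leq j<d_1$ are linearly independent over $K$. The nonzero elements of their span therefore have $d_1(d_2+1)\geq d_1d_2+2$ distinct orders at $P$. These functions have degree at most $2d_1d_2\leq24(g-1)^2<p$, so their orders are multiples of $b$ in $[0,2d_1d_2]$. There are at most $d_1d_2+1$ such integers, a contradiction.
\end{proof}

\begin{theorem}
\label{THM:SLOPE}
Let $p>24g^2$, and let $Z\subset\cM_g$ be an irreducible subvariety whose generic curve has smallest slope $\lambda>0$. Then
$$\dim Z\leq g-3+\lfloor1/\lambda\rfloor,$$
and $\dim Z\leq\lfloor1/\lambda\rfloor-1$ if $Z\subset\cH_g$. In particular, the supersingular locus has dimension at most $g-1$ in $\cM_g$ and at most $1$ in $\cH_g$.
\end{theorem}

\begin{proof}
Here $f=0$, so $U=0$ and $\alpha$ is horizontal. By Lemma \ref{LEM:ADJOINT} it suffices to find a primitive $E$ such that $\Theta_E$ has codimension at most $r-1$ in $\Theta$. Consider the separable morphisms $\pi:C\to X$ of degree at least $2$ onto smooth curves of genus at least $2$. Up to isomorphisms of $X$ there are finitely many of them, by the theorem of de Franchis and Severi (see \cite{Kani}).

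If there are none, then $E=\langle\alpha,\beta\rangle$ is primitive, where $\beta$ is given by Lemma \ref{LEM:BETA}. By part (i) of that lemma, the condition $\nabla_\partial\beta\in K\alpha$ defines a subspace of $\Theta$ of codimension at most $r-1$. This subspace is contained in $\Theta_E$.
\vspace{2mm}

Otherwise, let $\pi$ be any of these morphisms. Its degree is at most $g-1<p$, so
$$D=\pi^*H^1_{dR}(X/K)\oplus\ker\pi_*$$
is an orthogonal decomposition into nonzero symplectic subspaces. They are stable under $F$, since $\pi^*\pi_*$ comes from an endomorphism of the Jacobian. Neither is contained in the isotropic space $H$, so $F$ is nonzero and nilpotent on both. Each summand thus contains an element $F^iy\neq0$ with $i\geq1$ and $F^{i+1}y=0$, which is a horizontal regular differential.

Let $H^\nabla$ be the $k$-vector space of horizontal elements of $H$. We have shown that its $K$-span has dimension at least $2$, and that it is contained in none of the finitely many spaces $\pi^*H^0(\omega_X)$. As $k$ is infinite, there is $\eta\in H^\nabla$ outside all of them. Choose $\eta'\in H^\nabla\setminus K\eta$. Then $E=\langle\eta,\eta'\rangle$ is primitive and $\Theta_E=\Theta$.
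\end{proof}

By Theorem \ref{THM:MAIN}, both bounds are attained for $\lambda=1/g$. The supersingular locus of $\cA_g$ has pure dimension $\lfloor g^2/4\rfloor$ (\cite{LO}), so for $g=2,3,4$ the components of the supersingular loci of $\cM_g$ and $\cH_g$ have dimension at least $g-1$ and $1$ respectively. In these genera the bounds are thus attained on every component. We have not tried to optimize the condition on $p$.

\end{document}
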